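\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ch}{Ch}

\title{Localisation and Hall plateaux for interacting topological insulators}
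\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study topological insulators with both interactions and disorder, allowing the Fermi level to lie in the impurity band. The systems are band insulators with weak interactions, dilute impurities of arbitrary bounded strength, and a small, exponentially decaying random perturbation of all charge-conserving couplings. We prove in every dimension that the ground state is localised. In two dimensions the Hall conductance is given by the Chern number of the clean bands while the density ranges over an interval. This establishes a Hall plateau for interacting electrons with no assumption on the many-body spectrum. The main tool is an exact elimination of gapped degrees of freedom from the ground state of a gapless Hamiltonian.
\end{abstract}

\maketitle

Keywords: Topological insulators, quantum Hall effect, interacting fermions, localisation

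Subject classification: Primary 81V70, Secondary 82B44

\tableofcontents

\section{Introduction}

The plateaux of the quantum Hall effect are due to disorder. As long as a spectral gap stays open, the number of electrons cannot change with the chemical potential. A plateau extends over a range of densities, and so requires states at the Fermi level that can be filled without affecting transport. The $K$-theoretic description of topological insulators by Bourne, Kellendonk and Rennie \cite{BKR} starts from a gapped one-particle Hamiltonian, and the removal of the gap is one of the open problems with which that paper ends.

Two idealisations are involved here, the gap and the absence of interactions. Each has been removed on its own. For independent electrons, Anderson localisation replaces the gap. For interacting electrons, the Hall conductance is quantised when the many-body Hamiltonian is gapped. A sample on a plateau satisfies neither hypothesis, and we know of no interacting lattice model for which a plateau has been proved. {\em Our aim is to prove localisation of the ground state, and the existence of a Hall plateau, with interactions and disorder present together.}

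We consider lattice fermions on a torus of side $L$ with Hamiltonian
\begin{equation}\label{eq:model}
H=\dG(h-\mu)+\sum_x\big(V_x+\xi_xW_x+\eta\,\Xi_x\big).
\end{equation}
Here $\mu$ lies in a gap of a periodic operator $h$, and the $V_x$ are weak interactions. The $W_x$ are impurities, which may be strong and are switched on with a small probability $\rho$. They can fill the gap with spectrum. The last term adds an independent random number to every charge-conserving coupling, with an amplitude that decays exponentially in the size of the coupling. Its strength $\eta$ may be smaller than any power of $\rho$. None of these parameters depends on $L$.

Theorem \ref{thm:main} describes the ground state in any dimension. After stacking with a clean conjugate insulator, it is the image of a product state over small random clusters under a unitary that is almost local, uniformly in the disorder. Its correlations decay faster than any power on average, and it is insensitive to boundary conditions. Theorem \ref{thm:anderson} gives the same product structure and decay for the weakly interacting Anderson model at strong disorder. In dimension two we prove that the Hall conductance $\sigma(H)$ of a single sample, with no average over fluxes, satisfies
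\[
\bP\Big(\,\big|2\pi\sigma(H)-\Ch(P)\big|\le e^{-\sqrt L}\,\Big)\ \ge\ 1-e^{-c(\log L)^{5/4}},
\]
where $P$ is the Fermi projection of $h$. If the impurities bind a state in the gap, this holds while the density runs through an interval of length at least $\rho/4$ (Corollary \ref{cor:plateau}). The index pairing of the clean $K$-theory class therefore continues to compute the response when both idealisations are dropped.

The difficulty is one of scales. Excitations of energy $\gamma$ are expected at a spacing of order $\gamma^{-1/d}$. Resolving them takes a time $\gamma^{-1}$, in which a Lieb--Robinson bound allows a signal to travel a distance $\gamma^{-1}$. The high-energy degrees of freedom that carry this signal must be removed first, but Schrieffer--Wolff expansions for doing so are in general only asymptotic. We show that they can be removed \emph{exactly} from the ground state, although not from the Hamiltonian (Theorem \ref{thm:disentangle}). The variational principle then gives an exact effective Hamiltonian on a sparser set of sites, and the step can be repeated.

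The term $\eta\,\Xi$ is a real restriction on the model. It is used once, to exclude accidental degeneracies of finite clusters. For $\eta=0$ our results are conditional on a weak Wegner estimate (Remark \ref{rem:wegner}).

\subsection{Relation to other work}
For independent electrons, quantisation in a mobility gap is due to Bellissard, van Elst and Schulz-Baldes \cite{BES}, see also \cite{AG}. The corresponding bulk-edge correspondence was proved in \cite{EGS}. More recently Stoiber treated the stability of strong invariants in all symmetry classes \cite{St}, and Becker and Yang obtained absolutely continuous edge spectrum \cite{BY}. All of these are one-particle results.

For interacting electrons, the Hall conductance was identified with an adiabatic curvature in \cite{AS,NTW}. Hastings and Michalakis proved its quantisation assuming a gap \cite{HM}, and their argument was developed in \cite{BBDF,KS}. Giuliani, Mastropietro and Porta proved that weak interactions do not change the conductance of a gapped periodic system \cite{GMP}. The work closest to ours in aim is that of Hastings \cite{Ha10}, who derives consequences for correlations and the Hall conductance from an \emph{assumed} many-body mobility gap.

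Localisation of interacting ground states is known for models with a positive path integral representation \cite{CKP} and for quasi-periodic fermionic chains \cite{Ma}. For random spin chains there are results at all energies under an assumption on level statistics \cite{Im}, and results on fixed energy intervals above the ferromagnetic vacuum \cite{EK}. The papers \cite{BDDF,HTW} control the ground state of a gapped system far from a strong perturbation, but do not determine it near a positive density of such perturbations.

Several ingredients below are borrowed. Energy filters and Lieb--Robinson bounds are used as in \cite{HK}, and the doubling of a Chern insulator as in \cite{Ha19}. The averaging step in Theorem \ref{thm:disentangle} is that of the local normal forms in \cite{ADHH,BHM}. The hierarchy of isolated islands goes back to Fr\"ohlich and Spencer \cite{FS}. Lemma \ref{lem:isolation} is an analogue of the isolation lemma of \cite{MVV}. The computation of the conductance from dressed charges follows \cite{BBDF,KS}.

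\subsection{Outline of the paper}
Section \ref{sec:prelim} introduces norms on interactions and proves the propagation estimates that we need. Section \ref{sec:decimation} contains the exact decimation, which is deterministic. In Section \ref{sec:disorder} we iterate it for the model \eqref{eq:model}. Section \ref{sec:hall} treats the Hall conductance and the density. We finish with some open problems.

\section{Preliminaries on interactions and locality}\label{sec:prelim}

\subsection{Fermion algebras}
Let $\Lambda=(\Z/L\Z)^d$ with the sup-distance $|x-y|$, and let $B(S,r)$ be the closed $r$-neighbourhood of $S$. Sites at distance one are joined by an edge. Each site carries finitely many fermion modes. The modes in $S$ generate a full matrix algebra $\A(S)$, with number operator $N_S$, and we put $N=N_\Lambda$. An operator has \emph{charge} $q$ if $[N,O]=qO$ and is \emph{neutral} if $q=0$. A neutral element of $\A(S)$ commutes with $\A(\Lambda\setminus S)$.

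We use two kinds of partial expectation, see \cite{AM}. The tracial conditional expectation onto $\A(X)$ maps $\A(S)$ to $\A(S\cap X)$. If $p$ is a neutral minimal projection of $\A(X)$ and $O\in\A(S)$ is neutral, then $pOp=O'p$ with $O'\in\A(S\setminus X)$, and we call $O'$ the \emph{compression} of $O$. Both maps are contractions and preserve neutrality and self-adjointness.

\subsection{Expansions and their norms}
Give each edge a length in $[\theta,1]$ and let $\varrho$ be the resulting path metric. For a connected set $S$, let $D(S)$ be its diameter measured along paths inside $S$. Then $|S|\le(1+2D(S)/\theta)^d$, and $D(S\cup S')\le D(S)+D(S')$ if $S$ meets $S'$. Distances and diameters without further qualification refer to $|x-y|$.

An \emph{expansion} is a decomposition $O=\sum_SO_S$ over connected sets, with $O_S\in\A(S)$. We call $S$ the \emph{support} of $O_S$, even if $O_S$ acts on fewer sites. The expansion is \emph{anchored} at a site or a set if all its supports contain it. Put
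\[
|O|_\kappa=\sum_Se^{\kappa D(S)^{3/4}}\|O_S\|.
\]
An \emph{interaction} is a sum $\Phi=\sum_x\Phi_x$, where $\Phi_x$ is anchored at $x$ and has neutral self-adjoint terms. We set $\|\Phi\|_\kappa=\max_x|\Phi_x|_\kappa$ and write $\Phi_S$ for the sum of the terms with support $S$.

Throughout, $1/2\le\kappa-\delta<\kappa\le1$. The letter $M$ denotes a number of the form
\[
M=\big(C/(\theta\delta)\big)^C,\qquad C=C(d),
\]
which may increase from line to line. In a hypothesis such as $\eps\le1/M$, the constant $C$ is taken sufficiently large. Dividing $\delta$ by a constant preserves this form, so a fixed number of losses in $\kappa$ can be merged into one.

A support containing $x$ and $y$ has $D(S)\ge\theta|x-y|$. Summing over anchors gives
\begin{equation}\label{eq:sum}
\max_y\sum_{S\ni y}|S|\,e^{(\kappa-\delta)D(S)^{3/4}}\|\Phi_S\|\le M\|\Phi\|_\kappa .
\end{equation}
We give a product of two overlapping terms the union of their supports. Only overlapping terms contribute to $[\Phi,O]$, so it has the same anchor as $O$ and
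\begin{equation}\label{eq:comm}
|[\Phi,O]|_{\kappa-\delta}\le M\|\Phi\|_\kappa|O|_\kappa .
\end{equation}

\subsection{Slow automorphisms}
Let $\tau$ be the Heisenberg evolution generated by a time-dependent interaction $\Phi(t)$ over a bounded interval. Let $\tau^X$ be the evolution generated by the terms with support in $X$.

\begin{prop}[Lieb--Robinson bound, \cite{HK,NSY}]\label{prop:LR}
Let $m$ be a metric on $\Lambda$ and
\[
v=2\int\max_y\sum_{Z\ni y}|Z|\,e^{\diam_mZ}\|\Phi_Z(t)\|\,dt .
\]
For $O\in\A(S)$, neutral $O'\in\A(S')$ and $X\supset S$,
\begin{align*}
\|[\tau(O),O']\|&\le2|S|\,\|O\|\,\|O'\|\,e^{v-m(S,S')},\\
\|\tau(O)-\tau^X(O)\|&\le|S|\,\|O\|\,e^{v-m(S,\Lambda\setminus X)}.
\end{align*}
\end{prop}

This form comes from the usual iteration, which bounds the left sides by time-ordered sums over chains of overlapping supports leading from $S$ to $S'$, or out of $X$. Chains of length $j$ contribute a factor $v^j/j!$, and the diameters along a chain add up to at least the distance covered.

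We will conjugate infinitely often, and so need a version with an arbitrarily small loss in $\kappa$. For integers $n\ge1$ put $w_n(S)=\exp(\kappa(D(S)+n)^{3/4})$.

\begin{defn}
An automorphism $\alpha$ is \emph{$\kappa$-slow} if for every $n$, every connected $S$ and every $O\in\A(S)$ there is an expansion $\alpha(O)=\sum_{S'\supset S}O_{S'}$ with
\[
\sum_{S'}w_n(S')\|O_{S'}\|\le\exp(3n^{-1/8})\,w_n(S)\|O\|.
\]
\end{defn}

If $\alpha$ is a product of $n$ slow automorphisms, we use the weight $w_n$ for each factor. This gives an expansion with the same anchor as $O$ and
\begin{equation}\label{eq:product}
|\alpha(O)|_\kappa\le\exp(4n^{7/8})\,|O|_\kappa .
\end{equation}

\begin{lemma}\label{lem:slow}
\emph{(a)} If $\int\|\Phi(t)\|_{\kappa+\delta}\,dt\le1/M$, then $\tau$ is $\kappa$-slow.

\emph{(b)} Suppose that all supports of $\Phi$ have $D(Z)\le s$, where $s\le c(d)/\log(3/\theta)$, and that
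\[
s\int\max_y\sum_{Z\ni y}|Z|\,\|\Phi_Z(t)\|\,dt\le\frac1{4e}.
\]
Then $\tau$ is $\kappa$-slow for every $\kappa\le1$.
\end{lemma}

\begin{proof}
Let $O\in\A(S)$ have norm one. Put $g=(D(S)+n)^{1/8}$ and $X_r=\{y:\varrho(y,S)\le r\}$. This set is connected and $D(X_r)\le D(S)+2r$. By concavity,
\begin{equation}\label{eq:thick}
w_n(X_{g+j})\le e^{2j}\exp(\tfrac32n^{-1/8})\,w_n(S),\qquad j\ge0 .
\end{equation}
We also have $n\le g^8$ and $|S|\le|X_g|\le(6/\theta)^dg^{8d}$.

(a) Let $X=X_g$. Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
\tau_{0,t}(O)=\tau^X_{0,t}(O)+\sum_Z\int_0^t\tau_{0,u}\big(i[\Phi_Z(u),\tau^X_{u,t}(O)]\big)\,du ,
\end{equation}
where $Z$ meets $X$ and is not contained in it. Such $Z$ satisfy $\varrho(S,Z)+D(Z)>g$. Apply Proposition \ref{prop:LR} to $\tau^X$ with $m=\frac\delta2\varrho^{3/4}$, for which $v\le1$. Together with \eqref{eq:sum}, \eqref{eq:thick} and $w_n(X\cup Z)\le w_n(X)e^{\kappa D(Z)^{3/4}}$, this gives
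\begin{align*}
\sum_Zw_n(X\cup Z)\,\|[\Phi_Z(u),\tau^X_{u,t}(O)]\|
&\le M|S||X|\,e^{-\delta g^{3/4}/2}\,\|\Phi(u)\|_{\kappa+\delta}\,w_n(S)\\
&\le\frac Mn\,\|\Phi(u)\|_{\kappa+\delta}\,w_n(S).
\end{align*}
The time integral is at most $w_n(S)/2n$. Now apply \eqref{eq:duhamel} to each commutator, with support $X\cup Z$, and repeat. The remainders tend to zero geometrically. The resulting expansion has weight at most $\exp(\frac32n^{-1/8})(1-\frac1{2n})^{-1}w_n(S)$, which suffices.

(b) Proposition \ref{prop:LR} with $m=\varrho/s$ has $v\le1/2s$. Hence $\|\tau(O)-\tau^{X_r}(O)\|\le|S|e^{-r/2s}$ for $r\ge1$. We expand
\[
\tau(O)=\tau^{X_g}(O)+\sum_{j\ge0}\big(\tau^{X_{g+j+1}}(O)-\tau^{X_{g+j}}(O)\big).
\]
By \eqref{eq:thick} the weight is at most $\exp(\frac32n^{-1/8})(1+C|S|e^{-g/2s})\,w_n(S)$. The assumption on $s$ gives $C|S|e^{-g/2s}\le1/n$.
\end{proof}

These expansions preserve charge and self-adjointness term by term. The lemma also applies to $\tau^{-1}$, whose generator obeys the same bounds.

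\begin{remark}[Locality of the construction]\label{rem:local}
Every expansion in this section and the next is given by a formula in which supports only grow. Apart from numerical parameters, its term with support $S$ depends only on the terms of the data with support in $S$, the lengths of the edges with an endpoint in $S$, and the cells of Section \ref{sec:decimation} that meet $S$. Indeed $D(S)$ involves only edges inside $S$, and whether $X_r$ equals a given set $X$ is decided by the edges with an endpoint in $X$. Moreover, if all the data lie in a subalgebra $\A(A)$, then so does the result.
\end{remark}

\section{Exact decimation of low-energy states}\label{sec:decimation}

\subsection{Relations satisfied by the ground state}
Let $\calG(H,\gamma)$ be the span of the eigenvectors of $H$ with energy less than $\gamma/2$ above the ground state. Write $\tau_t(a)=e^{itH}ae^{-itH}$ and $\hat f(E)=\int f(t)e^{-iEt}dt$. Taking matrix elements between eigenvectors shows that
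\begin{equation}\label{eq:filter}
\int f(t)\tau_t(a)\,dt\quad\text{vanishes on }\calG(H,\gamma)\quad\text{if }\hat f=0\text{ on }(-\infty,\gamma/2].
\end{equation}
No gap is needed for this. We choose compactly supported cut-off functions $\hat f$ of a suitable Gevrey class, so that $|f(t)|\le C\exp(-|t|^{9/10})$. This decay beats the growth in \eqref{eq:product}.

A \emph{cell} is a connected set $\Delta$ with $D(\Delta)\le1$.

\begin{prop}\label{prop:relation}
Let $H=H^s+H^l$ be a sum of interactions with $\|H^l\|_\kappa\le J\le\gamma/M$. Suppose that the evolution $\tau^s_t$ of $H^s$ is slow, for all values of $\kappa$, when $|t|\le1/\gamma$. Let $\Delta$ be a cell, and let $a\in\A(\Delta)$ have norm one, definite charge and $[H^s,a]=-Ea$ with $E\ge\gamma$. Then there is an expansion $\beta$, anchored at $\Delta$ and of the same charge as $a$, such that
\[
(a+\beta)\,\calG(H,\gamma)=0,\qquad|\beta|_{\kappa-\delta}\le MJ/\gamma .
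\]
\end{prop}

\begin{proof}
In the interaction picture, $\tau_t$ is the product of $\tau^s_t$ and the evolution generated by $\tau^s_u(H^l)$, $u\in[0,t]$. For $|t|\le1/\gamma$ this generator has norm at most $e^4J$, so both factors are slow by Lemma \ref{lem:slow}. For general $t$, therefore, $\tau_t$ is a product of $2\lceil\gamma|t|\rceil$ slow automorphisms.

Fix a filter $\phi$ as above with $\hat\phi(0)=1$ and $\hat\phi$ supported in $[-\frac12,\frac12]$. Let $f(t)=\gamma\phi(\gamma t)e^{iEt}$. Since $\tau^s_t(a)=e^{-iEt}a$, Duhamel's formula gives $\int f(t)\tau_t(a)\,dt=a+\beta$ with
\[
\beta=\int\gamma\phi(\gamma t)\int_0^te^{iEu}\,\tau_u\big(i[H^l,a]\big)\,du\,dt .
\]
The claims follow from \eqref{eq:filter}, \eqref{eq:comm} and \eqref{eq:product}.
\end{proof}

\subsection{The disentangling unitary}
The relations just obtained are small perturbations of commuting constraints. They need not commute, and we have no control of their common kernel. They can nevertheless be rotated back to the unperturbed constraints.

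\begin{thm}\label{thm:disentangle}
Let $\Delta$ run through a family of disjoint cells, let $Q_\Delta\in\A(\Delta)$ be neutral projections, and let $\calG$ be a subspace of the Fock space. Suppose that
\[
(Q_\Delta+\beta_\Delta)\,\calG=0,\qquad|\beta_\Delta|_\kappa\le\eps\le1/M ,
\]
where $\beta_\Delta$ is anchored at $\Delta$ and has neutral terms. Then there is a unitary $U$ such that
\[
Q_\Delta U\calG=0\quad\text{for all }\Delta .
\]
It is generated by an interaction with $\int\|G(t)\|_{\kappa-\delta}\,dt\le M\eps$, and conjugation by $U$ is $(\kappa-\delta)$-slow.
\end{thm}

\begin{proof}
We describe one step of a Newton iteration. We write $\calO(\eps^j)$ for an anchored expansion, or an interaction, of norm at most $M\eps^j$ after a loss $\delta$ in $\kappa$. Whenever necessary we enlarge a support by all the cells that it meets. This increases $D$ by at most two and costs a constant factor.

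Let $F=\sum_\Delta Q_\Delta$. It has integer spectrum, and $X\mapsto X(t)=e^{itF}Xe^{-itF}$ preserves enlarged supports. Write $\bar X$ for the average of $X(t)$ over $[0,2\pi]$. Each term of $\bar X$ commutes with $F$. The self-adjoint operator
\[
\sum_\Delta(Q_\Delta+\beta_\Delta)^*(Q_\Delta+\beta_\Delta)=F+V,\qquad V=\calO(\eps),
\]
vanishes on $\calG$. Put $G=\frac1{2\pi}\int_0^{2\pi}(t-\pi)V(t)\,dt$. Then $G=\calO(\eps)$, and integration by parts gives $i[G,F]=\bar V-V$. Taylor's formula with integral remainder, \eqref{eq:comm} and Lemma \ref{lem:slow}(a) yield
\begin{align*}
F'&:=e^{iG}(F+V)e^{-iG}=F+\bar V+\calO(\eps^2),\\
Q_\Delta+X_\Delta&:=e^{iG}(Q_\Delta+\beta_\Delta)e^{-iG},\qquad X_\Delta=\calO(\eps).
\end{align*}
Both operators vanish on $\calG'=e^{iG}\calG$. Since $e^{-itF'}$ is the identity on $\calG'$, the operator $e^{itF'}(Q_\Delta+X_\Delta)e^{-itF'}$ vanishes there too.

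For $0\le t\le2\pi$ the evolution of $F'$ is that of $F$ composed with a slow automorphism, by the interaction picture. Two applications of Duhamel's formula give
\[
e^{itF'}(Q_\Delta+X_\Delta)e^{-itF'}=Q_\Delta+it[\bar V,Q_\Delta]+X_\Delta(t)+\calO(\eps^2).
\]
We average over $t$ and multiply on the left by $Q_\Delta$. The result is that
\begin{equation}\label{eq:averaged}
Q_\Delta+\sum_SQ_\Delta Y_S+\calO(\eps^2)\quad\text{vanishes on }\calG',
\end{equation}
where the $Y_S$ are the terms of $Y=i\pi[\bar V,Q_\Delta]+\bar X_\Delta=\calO(\eps)$.

Each $Y_S$ commutes with $F$. It therefore commutes with $F_S=\sum_{\Delta'\subset S}Q_{\Delta'}$ and with the projection $P_S$ onto the kernel of $F_S$. As $\Delta\subset S$, we get $Q_\Delta Y_SP_S=Q_\Delta P_SY_S=0$. Let $F_S^{-1}$ be the inverse of $F_S$ on its range, extended by zero, which has norm at most one. On $\calG'$ we then have
\[
Q_\Delta Y_S=\sum_{\Delta'\subset S}Q_\Delta Y_SF_S^{-1}Q_{\Delta'}=-\sum_{\Delta'\subset S}Q_\Delta Y_SF_S^{-1}X_{\Delta'} .
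\]
There are at most $|S|$ summands, and every support of $X_{\Delta'}$ meets $S$. So the sum over $S$ of the right side is $\calO(\eps^2)$. Substituting in \eqref{eq:averaged}, we obtain the hypothesis of the theorem for $\calG'$, with $\kappa-\delta$ and $M\eps^2$ in place of $\kappa$ and $\eps$.

Now iterate, with the loss $2^{-j-2}\delta$ at step $j\ge0$. The bounds obey $\eps_{j+1}=C^jM\eps_j^2$. Under our assumption on $\eps$ they decay doubly exponentially, and the generators satisfy $\sum_j\|G_j\|_{\kappa-\delta/2}\le M\eps$. Since $\Lambda$ is finite, $U=\lim_je^{iG_j}\cdots e^{iG_0}$ exists, and passing to the limit in the relations gives $Q_\Delta U\calG=0$. Running step $j$ for a time $2^{-j-1}$ defines $G(t)$. Slowness follows from Lemma \ref{lem:slow}(a).
\end{proof}

\section{The disordered ground state}\label{sec:disorder}

\subsection{The model}
Let $h$ be a self-adjoint, translation invariant, finite range operator on $\ell^2(\Z^d,\C^\nu)$, which we place on $\Lambda$. Rational magnetic fields are included by enlarging the unit cell. Let $I$ be a compact interval at distance $\gamma_0>0$ from the spectrum of $h$. We take $\mu\in I$ and write $P$ for the spectral projection of $h$ below $I$.

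In \eqref{eq:model}, $V_x$ and $W_x$ are possibly random expansions anchored at $x$, with neutral self-adjoint terms whose supports have diameter at most $L/100$. With all edge lengths equal to one, we assume
\[
|V_x|_1\le\eps,\qquad|W_x|_1\le K,\qquad\xi_x\in\{0,1\},\qquad\bP(\xi_x=1)\le\rho .
\]
Sites with $\xi_x=1$ are called \emph{impurities}.

A \emph{monomial} is a product $\fm=c^*_{u_1}\cdots c^*_{u_j}c_{v_1}\cdots c_{v_j}$ with $j\ge1$, where the $u_i$ and the $v_i$ are strictly increasing for some fixed order of the modes. For each monomial choose a smallest connected set $S_\fm$ containing its sites, and a point $x_\fm\in S_\fm$. Put
\[
\Xi_x=\sum_{x_\fm=x,\ |S_\fm|\le L/100}e^{-\lambda|S_\fm|}\,(z_\fm\fm+\bar z_\fm\fm^*).
\]
The real and imaginary parts of the $z_\fm$ are uniform on $[-1,1]$, and independent of each other and of everything else. We fix any $\lambda\ge\lambda_0(d,\nu)$, so that $|\Xi_x|_1\le1$. The data $\omega_x=(V_x,W_x,\xi_x,\Xi_x)$ are assumed independent for different $x$.

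We also introduce a decoupled second copy of the modes with Hamiltonian $H^c=\dG(\mu-h)$. It has a unique ground state $\Psi^c$ and a gap of at least $\gamma_0$.

\begin{thm}\label{thm:main}
Given $h$, $I$, $K$ and $\lambda$, there are $\eps_0,\rho_0>0$ with the following property. Let
\[
\eps\le\eps_0,\qquad\rho\le\rho_0,\qquad e^{-(\log\rho)^2}\le\eta\le\eps .
\]
For all large $L$ and each $\mu\in I$ there is an event $\Omega_L$ of probability at least $1-e^{-c(\log L)^{5/4}}$ such that the following hold, with constants independent of $L$ and $\mu$.
\begin{enumerate}
\item On $\Omega_L$ the Hamiltonian \eqref{eq:model} has a unique ground state $\Psi$ in Fock space. Its next eigenvalue is higher by at least $e^{-\sqrt L}$.
\item On $\Omega_L$ there are a partition of $\Lambda$ into clusters $\Gamma$ of diameter at most $\sqrt L$, vectors $\psi_\Gamma$ of definite charge and a neutral unitary $U$ with
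\[
U(\Psi\otimes\Psi^c)=\bigotimes\nolimits_\Gamma\psi_\Gamma .
\]
For $O\in\A(S)$ and $q,r\ge1$, both $UOU^*$ and $U^*OU$ lie within $C_q|S|\,\|O\|\,r^{-q}$ of $\A(B(S,r))$. The probability that a given site lies in a cluster of diameter greater than $r$ is at most $e^{-(\log r)^{5/4}}$.
\item For $O\in\A(S)$ and $O'\in\A(S')$ of norm one, and every $q$, the ground state expectations satisfy
\[
\bE\,\big|\langle OO'\rangle-\langle O\rangle\langle O'\rangle\big|\le C_q(|S|+|S'|)\dist(S,S')^{-q}.
\]
\item On $\Omega_L$, let $H'$ be obtained by an arbitrary admissible change of $\xi_y$ and $W_y$ for $|y-x|>L/10$. If $O\in\A(\{x\})$ has norm one, its expectations in $\Psi$ and in any ground state of $H'$ differ by at most $e^{-cL^{3/4}}$.
\end{enumerate}
\end{thm}

For $K$ large enough, the changes in (4) include cutting the sample open and adding strong interactions along the cut. We also obtain localisation at strong disorder.

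\begin{thm}\label{thm:anderson}
Let $\nu=1$ and $H=\sum_x\big((v_x-\mu)c_x^*c_x+V_x+\eta\,\Xi_x\big)$, where the $V_x$ contain the hopping and the interactions. Suppose that the data at different sites are independent, that $|v_x|,|\mu|\le K$, and that $v_x$ has a density bounded by $K$. If $\eps$ is small and $e^{-(\log\eps)^2}\le\eta\le\eps$, then \emph{(1)--(3)} of Theorem \ref{thm:main} hold, with no second copy.
\end{thm}

The proofs occupy the rest of this section. We work with $\bar H=H+H^c$, and the algebras $\A(S)$ now include the second copy. The constructions of Sections \ref{sec:bands} and \ref{sec:islands} are carried out for \emph{every} realisation of the disorder.

\subsection{Removing the bands}\label{sec:bands}
Here all edge lengths are one, and we call the metric $\varrho_0$. The self-adjoint unitary
\[
\mathsf w=\begin{pmatrix}1-P&P\\P&1-P\end{pmatrix}=\exp\big(i\pi(1-\mathsf w)/2\big)
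\]
conjugates $(h-\mu)\oplus(\mu-h)$ to $|h-\mu|\oplus(-|h-\mu|)$. The kernel of $P$ decays exponentially, uniformly in $L$. So conjugation by the second quantisation $U_{\mathsf w}$ is a product of a bounded number of slow automorphisms, and
\[
U_{\mathsf w}\bar HU_{\mathsf w}^*=H^0+V'+W',\qquad H^0=\dG\big(|h-\mu|\oplus(-|h-\mu|)\big).
\]
For $\kappa=9/10$ the three interactions have norms at most $C$, $C\eps$ and $C$, and $W'$ is anchored at the impurities. Constants may now depend on $h$, $I$, $K$ and $\lambda$.

Let $a_{x,1},\dots,a_{x,2\nu}$ be the annihilation operators of the first copy and the creation operators of the second copy at $x$. Their evolution $\tau^0_t$ under $H^0$ contains only frequencies $E$ in the spectrum of $|h-\mu|$. Take a filter with $\hat f=1$ on this spectrum for all $\mu\in I$, and $\hat f=0$ below $\gamma_0/2$. With $\tau_t$ the full evolution, $\int f(t)\tau_t(a_{x,j})\,dt=a_{x,j}+\beta_{x,j}$, where
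\[
\beta_{x,j}=\int f(t)\int_0^t\tau_u\big(i[V'+W',\tau^0_{t-u}(a_{x,j})]\big)\,du\,dt .
\]
Both evolutions are products of at most $C(1+|t|)$ slow automorphisms.

Let $A_1$ be the set of sites within distance $r_0$ of an impurity. If $x\notin A_1$, every term involving $W'$ has $D(S)>r_0$. Hence $|\beta_{x,j}|_{4/5}\le C(\eps+e^{-cr_0^{3/4}})$. Let $P_x=\prod_j(1-a_{x,j}^*a_{x,j})$, a minimal projection of $\A(\{x\})$. We have
\[
1-P_x=\sum_j\Big(\prod_{i<j}(1-a_{x,i}^*a_{x,i})\Big)a_{x,j}^*\,a_{x,j},
\]
and we replace the last factor by $a_{x,j}+\beta_{x,j}$. By \eqref{eq:filter} this gives the hypothesis of Theorem \ref{thm:disentangle} for the cells $\{x\}$, $x\notin A_1$, with $Q_x=1-P_x$ and $\calG=U_{\mathsf w}\calG(\bar H,\gamma_0)$. We fix $\eps_0$ small and $r_0$ large so that the theorem applies, and call the resulting unitary $U_0$.

\subsection{Removing the islands}\label{sec:islands}
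Put $\ell_1=(\log\rho)^2$, which we may assume to be as large as we wish. For $k\ge1$ define
\begin{gather*}
\ell_{k+1}=\ell_k^{8/5},\qquad b_k=\ell_k^{3/2},\qquad m_k=\ell_k^{1/(30(d+1))},\\
\gamma_k=\exp(-\ell_k^{11/10}),\qquad\theta_k=\gamma_k^2,\qquad\kappa_k=\tfrac12+2^{-k-1},
\end{gather*}
and let $\theta_0=1$. We perform steps $k=1,\dots,k_*$, where $k_*$ is the largest index with $\ell_{k_*+1}\le\sqrt L$.

\subsubsection{Active sets and metrics}
We shall construct \emph{active sets} $A_1\supset A_2\supset\cdots$. An \emph{island of level $k$} is a non-empty set $\Gamma\subset A_k$ with
\[
\diam\Gamma\le\ell_k,\qquad|\Gamma|\le m_k,\qquad\dist(\Gamma,A_k\setminus\Gamma)>\ell_{k+1}/10 .
\]
Distinct islands of the same level are disjoint. The set $A_{k+1}$ is obtained by removing some of them from $A_k$.

Signals can travel quickly inside the active set, and we compensate by shrinking distances there. In the metric $\varrho_k$ an edge has length $\theta_j$, where $j\le k$ is the largest index such that both endpoints lie in $B(A_j,3b_j)$, and $j=0$ if there is none. The metrics decrease with $k$, and so do the associated norms. The next lemma shows that little length is lost away from the sites that remain active.

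\begin{lemma}\label{lem:geometry}
A path that avoids $B(A_{k+1},\ell_{k+1})$ and has endpoints at distance $r$ has $\varrho_k$-length at least $r/2-\ell_{k+1}$.
\end{lemma}

\begin{proof}
We prove the lower bound $c_kr-\ell_{k+1}$ by induction, with $c_0=1$. The path meets $B(A_k,3b_k)$ only in the sets $B(\Gamma,3b_k)$ around removed islands. These have diameter at most $7b_k$ and mutual distance at least $\ell_{k+1}/20$. Each time the path enters one of them, delete the portion up to its last visit to that set.

If this happens $j$ times, there remain $j+1$ pieces. Their $\varrho_k$- and $\varrho_{k-1}$-lengths agree, and the induction hypothesis applies to each. Let $s$ be the sum of the distances between their endpoints. Then $j\le1+20s/\ell_{k+1}$ and $r\le s+7b_kj$. The length of the path is therefore at least
\[
c_{k-1}s-(j+1)\ell_k\ \ge\ (c_{k-1}-160\,b_k/\ell_{k+1})\,r-9b_k .
\]
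Since $\sum_kb_k/\ell_{k+1}=\sum_k\ell_k^{-1/10}$ is small, we can take $c_k\ge1/2$.
\end{proof}

\subsubsection{The induction}
At the start of step $k$ we have the following.
\begin{itemize}
\item[(I1)] The set $\Lambda\setminus A_k$ is partitioned into clusters $\Gamma$ with neutral minimal projections $P_\Gamma\in\A(\Gamma)$. Their joint range $\calH_k$ contains $U_{<k}\,\calG(\bar H,\gamma_{k-1})$, where $U_{<k}=U_{k-1}\cdots U_0U_{\mathsf w}$.
\item[(I2)] Up to a constant, the compression of $U_{<k}\bar HU_{<k}^*$ to $\calH_k$ is an interaction $H_k$. Its terms lie in $\A(A_k)$, their supports meet $A_k$, and $\|H_k\|_{\kappa_k}\le Ce^{4k}$ in the metric $\varrho_{k-1}$.
\item[(I3)] Whether $x\in A_k$, and otherwise the cluster of $x$ and its projection, depend only on the $\omega_y$ with $y\in B(x,\ell_k/4)$. The terms with support $S$ of $H_k$ and of the generator of $U_{<k}$ depend only on the $\omega_y$ with $y\in B(S,\ell_k/4)$.
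\end{itemize}
For $k=1$ the clusters are single sites. We conjugate by $U_0$, compress each term while keeping its support, and discard the terms whose support misses $A_1$, which are scalars. The three statements follow from Section \ref{sec:bands} and Remark \ref{rem:local}.

By (I1) the compression has the same ground energy as $\bar H$, and an eigenvector of $U_{<k}\bar HU_{<k}^*$ that lies in $\calH_k$ is an eigenvector of the compression. Since $\A(A_k)$ is a full matrix algebra, $H_k$ has the same spectrum on $\calH_k$ as on the whole Fock space. Hence
\begin{equation}\label{eq:lowspace}
U_{<k}\,\calG(\bar H,\gamma_k)\subset\calG(H_k,\gamma_k).
\end{equation}

Split $H_k=H^s+H^l$, where $H^s$ contains the terms with $D(S)\le b_k$ in the metric $\varrho_{k-1}$. With $\delta=2^{-k}/12$,
\begin{equation}\label{eq:long}
\|H^l\|_{\kappa_k-\delta}\le J_k:=Ce^{4k}\exp(-\delta\,\ell_k^{9/8}).
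\end{equation}
By Lemma \ref{lem:geometry}, a site at distance $r$ from $A_k$ has $\varrho_{k-1}$-distance at least $r/2-2\ell_k$ from it. So all supports of $H^s$ lie in $B(A_k,3b_k)$. This has two consequences.

First, a support of $H^s$ that meets an island $\Gamma$ lies in $B(\Gamma,3b_k)$, because it is connected. The sum $h_\Gamma$ of these terms thus belongs to $\A(\Gamma)$, and $H^s-h_\Gamma$ commutes with $\A(\Gamma)$. We call $\Gamma$ \emph{resonant} if the two lowest eigenvalues of the matrix $h_\Gamma$, counted with multiplicity, differ by less than $\gamma_k$. We obtain $A_{k+1}$ by removing all non-resonant islands. These become clusters, with $P_\Gamma$ the projection onto the ground state $\psi_\Gamma$ of $h_\Gamma$.

Second, the supports of $H^s$ have $D(S)\le s:=b_k\theta_k/\theta_{k-1}$ in the metric $\varrho_k$. Equation \eqref{eq:sum} for $\varrho_{k-1}$ gives $\sum_{Z\ni y}|Z|\,\|H^s_Z\|\le Ce^{4k}\theta_{k-1}^{-C}$. As $\theta_k=\gamma_k^2$, the product of this bound with $s/\gamma_k$ is small. By Lemma \ref{lem:slow}(b), the evolution of $H^s$ is slow in $\varrho_k$ for $|t|\le1/\gamma_k$.

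From now on we use $\varrho_k$, so that $M\le\exp(C\ell_k^{11/10})$. For a non-resonant island take the cell $\Delta=B(\Gamma,3b_k)$. Let $e$ run through an orthonormal basis of excited eigenvectors of $h_\Gamma$ of definite charge, and put $a_e=|\psi_\Gamma\rangle\langle e|\in\A(\Gamma)$. There are at most $4^{\nu m_k}\le1/\gamma_k$ of them. Proposition \ref{prop:relation} applies to each, and so
\[
\sum_ea_e^*(a_e+\beta_e)=(1-P_\Gamma)+\beta_\Delta,\qquad|\beta_\Delta|_{\kappa_k-2\delta}\le MJ_k/\gamma_k^2,
\]
vanishes on the space \eqref{eq:lowspace}. Because $9/8>11/10$, Theorem \ref{thm:disentangle} applies. It gives a unitary $U_k\in\A(A_k)$ whose generator satisfies
\begin{equation}\label{eq:generator}
\int\|G_k(t)\|_{\kappa_{k+1}}\,dt\le\exp(-\ell_k^{1.11}).
\end{equation}

Since $U_k$ commutes with the earlier projections, (I1) holds for $k+1$. We obtain $H_{k+1}$ by compressing $U_kH_kU_k^*$ term by term and discarding the scalar terms whose support misses $A_{k+1}$. Then (I2) follows from \eqref{eq:product} with $n=1$. Finally, the edge lengths at $x$, the island containing $x$, the operator $h_\Gamma$ and the cell containing $x$ are determined by the disorder within distance $\ell_{k+1}/10+Cb_k\le\ell_{k+1}/4$ of $x$. Remark \ref{rem:local} now gives (I3). This completes the induction.

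\subsubsection{Locality of the unitary}
We record two bounds. Conjugating successively, in decreasing metrics, gives
\begin{equation}\label{eq:Uexp}
|U_{<k}OU_{<k}^*|_{1/2}\le Ce^{4k}|O|_1 ,
\end{equation}
with the metric $\varrho_{k-1}$ on the left and $\varrho_0$ on the right.

Next apply Proposition \ref{prop:LR} to the generator of $U_{<k}$, with $m(x,y)=q\log(1+|x-y|)$. In the metric $\varrho_j$ we have $\diam Z\le D(Z)/\theta_j$. By \eqref{eq:generator}, step $j$ contributes at most $\exp(C_q\ell_j^{1.1}-\ell_j^{1.11})$ to $v$. So $v\le C_q$, independently of $k$, $\ell_1$ and the disorder. Hence for $O\in\A(S)$ there is $O_r\in\A(B(S,r))$, of the same norm, with
\begin{equation}\label{eq:Upoly}
\|U_{<k}^*OU_{<k}-O_r\|\le C_q|S|\,\|O\|\,r^{-q}.
\end{equation}
It is neutral if $O$ is. The same bound holds for $U_{<k}OU_{<k}^*$.

\subsection{The probability of resonances}
We have no useful formula for $h_\Gamma$ as a function of the disorder. We use instead the concavity of the ground energy of the original Hamiltonian.

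\begin{lemma}\label{lem:isolation}
Let $H$ and $T$ be self-adjoint matrices with $\|T\|\le2$. Consider the set of $s\in\mathbb R$ for which $H+sT$ has two states, possibly mixed, whose mean energies exceed the ground energy by at most $2\gamma$ and whose expectations of $T$ differ by at least $\zeta$. This set has Lebesgue measure at most $64\gamma/\zeta^2$.
\end{lemma}

\begin{proof}
The ground energy $E(s)$ is concave with slopes in $[-2,2]$. So the function $2E(s)-E(s+t)-E(s-t)$ is non-negative and its integral is at most $4t^2$. On the set in question, use one state as a trial state at $s+t$ and the other at $s-t$. This bounds the function below by $t\zeta-4\gamma$. Take $t=8\gamma/\zeta$ and apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:resonance}
For $k\le k_*$, a given site $x$ lies in a resonant island of level $k$ with probability at most $e^{-\ell_k}$.
\end{lemma}

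\begin{proof}
Suppose that $\Gamma\ni x$ is resonant. Let $\psi^\pm$ be orthonormal eigenvectors of definite charge for the two lowest eigenvalues of $h_\Gamma$. Take a ground state of $H_k$ in $\calH_k$ of definite charge, restrict it to the complement of $\Gamma$, and form the product with $\psi^+$ or with $\psi^-$. This raises the expectation of $H^s$ by at most $\gamma_k$. By \eqref{eq:sum} and \eqref{eq:long} it raises that of $H^l$ by at most $2m_kMJ_k\le\gamma_k$.

Undoing $U_{<k}$ gives two states $\varpi^\pm$ whose energies for $\bar H$ exceed the minimum by at most $2\gamma_k$. The same is then true for $H$ and for $H^c$ separately. The projection $U_{<k}^*|\psi^+\rangle\langle\psi^+|U_{<k}$ has expectation one in $\varpi^+$ and zero in $\varpi^-$. By \eqref{eq:Upoly} with $q=2$, it lies within $1/10$ of a neutral operator on
\[
S=B(\Gamma,m_k)\subset B(x,2\ell_k),\qquad|S|\le\ell_k^{1/20}.
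\]
In both states the second copy is excited with probability at most $2\gamma_k/\gamma_0$. We may therefore compress this operator by the projection onto $\Psi^c$, with an error $C\sqrt{\gamma_k}$ in the expectations. We obtain a neutral $O$, acting on the physical modes in $S$, with $\|O\|\le1$ and $|\varpi^+(O)-\varpi^-(O)|\ge1/2$.

In the occupation basis, $O$ is a combination of at most $4^{\nu|S|}$ neutral matrix units with coefficients of modulus at most one. Each matrix unit is a signed sum of at most $2^{\nu|S|}$ monomials or constants. So there is a monomial $\fm$ on $S$ such that one of $T=\fm+\fm^*$ and $T=i(\fm-\fm^*)$ satisfies
\[
|\varpi^+(T)-\varpi^-(T)|\ge\zeta:=\tfrac12\,8^{-\nu\ell_k^{1/20}} .
\]

The monomials involving at most $\ell_k^{1/20}$ sites of $B(x,2\ell_k)$ form a deterministic list of length at most $e^{\ell_k}$. Each has $|S_\fm|\le5\ell_k^{1.05}\le L/100$, and so appears in \eqref{eq:model}. The coefficient of the corresponding $T$ contains an independent summand, uniform on an interval of length at least $2\eta\exp(-5\lambda\ell_k^{1.05})$. Condition on all the other variables and apply Lemma \ref{lem:isolation}. Since $\eta\ge e^{-\ell_1}$, the union bound over the list is
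\[
64\,e^{\ell_k}\gamma_k\,\zeta^{-2}\eta^{-1}\exp(5\lambda\ell_k^{1.05})\le e^{-\ell_k}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:density}
For $k\le k_*+1$ we have $\bP(x\in A_k)\le p_k:=\exp(-(\log\ell_k)^{5/4})$.
\end{prop}

\begin{proof}
For $k=1$ the probability is at most $(2r_0+1)^d\rho\le p_1$. Suppose that the claim holds up to $k$. By (I3), the events $\{y\in A_j\}$ are independent for sites at mutual distance greater than $\ell_j/2$. If $x\in A_{k+1}$, then one of the following occurs.
\begin{itemize}
\item[(a)] $x\in A_k$, and there is $y\in A_k$ with $\ell_k/2<|x-y|\le\ell_{k+1}$.
\item[(b)] $|A_k\cap B(x,\ell_k)|>m_k$.
\item[(c)] $A_k\cap B(x,\ell_k/2)$ is a resonant island containing $x$.
\end{itemize}
Since $p_{k+1}\ge p_k^{1.8}$, event (a) has probability at most $(3\ell_{k+1})^dp_k^2\le p_{k+1}/3$. Lemma \ref{lem:resonance} gives the same bound for (c).

For (b), let $n=\lceil(\log\ell_k)^2\rceil$. For $j<k$, a given ball of radius $\ell_{j+1}$ contains $n$ points of $A_j$ at mutual distance greater than $\ell_j$ with probability at most $((3\ell_{j+1})^dp_j)^n\le e^{-n}$. Likewise a ball of radius $2\ell_1$ contains $n$ impurities with probability at most $e^{-n}$. Outside an event of probability $k(3\ell_k)^de^{-n}\le p_{k+1}/3$, none of this happens for any centre in $B(x,\ell_k)$. In that case we cover $A_k\cap B(x,\ell_k)$ by at most $n$ balls of radius $\ell_{k-1}$ centred in this set, cover its intersection with each of them by at most $n$ balls of radius $\ell_{k-2}$, and so on. The set thus has at most $n^k(2r_0+1)^d$ points. As $k\le3\log\log\ell_k$, this is less than $m_k$.
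\end{proof}

\subsection{Proofs of the localisation theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega_L$ be the event that $A_{k_*+1}$ is empty, and let $U=U_{<k_*+1}$. Since $\ell_{k_*+1}\ge L^{5/16}$, Proposition \ref{prop:density} gives the bound on $\bP(\Omega_L)$.

On $\Omega_L$ the space $\calH_{k_*+1}$ is one-dimensional, and by (I1) so is $\calG(\bar H,\gamma_{k_*})$. This proves (1), because $\gamma_{k_*}/2\ge e^{-\sqrt L}$. It also gives the product formula in (2), and the locality of $U$ is \eqref{eq:Upoly}. If the cluster of $x$ has diameter greater than $r$, then $x\in A_k$ for some $k$ with $\ell_k>r$. This has probability at most $e^{-(\log r)^{5/4}}$.

For (3), let $r=\dist(S,S')/4$. We approximate $UOU^*$ and $UO'U^*$ in $B(S,r)$ and $B(S',r)$. The expectation of the product of these approximations factorises unless one cluster meets both sets. By (2), the probability of this event, and that of the complement of $\Omega_L$, are at most $C_q|S|r^{-q}$.

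For (4), run the construction for $H'$ as well. By (I3) and Remark \ref{rem:local}, no site of $B(x,L/20)$ remains active, and the clusters and cluster states there are those of $H$. The terms of $UOU^*$ with support in $B(x,L/50)$ also agree for the two Hamiltonians. By Lemma \ref{lem:geometry}, a connected support that contains $x$ and leaves this ball has $D(S)\ge L/200$ in either metric $\varrho_{k_*}$. By \eqref{eq:Uexp} these terms have total norm at most $e^{-cL^{3/4}}$. Statement (I1) for $H'$ now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anderson}]
Only Section \ref{sec:bands} changes. Put $\gamma_0=\sqrt\eps$ and $A_1=\{x:|v_x-\mu|<\gamma_0\}$. For $H^s$ take the on-site potential, whose evolution preserves supports. For $x\notin A_1$ apply Proposition \ref{prop:relation} to $a=c_x$ if $v_x>\mu$ and to $a=c_x^*$ otherwise, with $J=2\eps$. This gives $|\beta|_{4/5}\le C\sqrt\eps$, so Theorem \ref{thm:disentangle} applies with $Q_x=a^*a$. The remaining arguments hold with $r_0=0$, $\rho=2K\sqrt\eps$ and $\ell_1=(\log\eps)^2$.
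\end{proof}

\begin{remark}[The case $\eta=0$]\label{rem:wegner}
The lower bound on $\eta$ enters only in Lemma \ref{lem:resonance}. It can be replaced by the following hypothesis. For all $x$ and all $(\log\rho)^2\le\ell\le\sqrt L$, the Hamiltonian with $V_y$ and $W_y$ deleted outside $B(x,\ell)$ has a gap below $\exp(-\ell^{2/3})$ with probability at most $\exp(-(\log\ell)^2)$.

Indeed, resonance at $x$ is decided inside $B(x,\ell_{k+1}/4)$, so we may make this deletion with $\ell=\ell_{k+1}$. The states $\varpi^\pm$ have orthogonal supports, which forces a gap of at most $4\gamma_k<\exp(-\ell^{2/3})$. So event (c) in Proposition \ref{prop:density} again has probability at most $p_{k+1}/3$.
\end{remark}

\section{The Hall conductance and its plateaux}\label{sec:hall}

\subsection{Quantisation}
Let $d=2$. For $j=1,2$ the half-torus $X_j=\{0\le x_j<L/2\}$ has two boundary lines $\partial_j^\pm$. Let $J_j^\pm$ be the sum of the $i[N_{X_j},H_S]$ over the terms of $H$ whose supports cross $\partial_j^\pm$. Then $J_j^-$ is the derivative of $H$ with respect to a flux inserted along $\partial_j^-$. Let $R$ be the reduced resolvent of $H$ at its ground energy. With $e=\hbar=1$, the Kubo formula for the Hall conductance of the sample is
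\[
\sigma(H)=2\operatorname{Im}\,\langle RJ_1^-\Psi,\,RJ_2^-\Psi\rangle .
\]
This is the adiabatic curvature of \cite{AS,NTW,HM} at zero flux.

For $H_0=\dG(h-\mu)$, the number $2\pi\sigma(H_0)$ is a Riemann sum for the integral of the Berry curvature of $P$ over the Brillouin zone \cite{TKNN}. The integrand is analytic, so $2\pi\sigma(H_0)=\Ch(P)+O(e^{-cL})$. We use this formula to fix the sign of $\Ch$.

\begin{thm}\label{thm:hall}
Let $d=2$. Under the hypotheses of Theorem \ref{thm:main}, we have $|2\pi\sigma(H)-\Ch(P)|\le e^{-\sqrt L}$ on $\Omega_L$.
\end{thm}

\begin{proof}
The conductance is additive under stacking. Also $\sigma(H^c)=-\sigma(H_0)$, because the Fermi projection of the second copy is $1-P$. So it suffices to show that $\sigma(\bar H)\approx0$, where $\approx$ denotes equality up to an error $e^{-cL^{3/4}}$ in norm. Such errors remain of this form when multiplied by powers of $L$, or by $\|R\|\le e^{\sqrt L}$.

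Write $\tilde O=UOU^*$ and $\Phi=\bigotimes_\Gamma\psi_\Gamma$. From now on $H$, $J_j^\pm$, $R$ and the charges refer to the doubled system, and $\langle\cdot\rangle$ is the expectation in $\Phi$. By \eqref{eq:Uexp} and Lemma \ref{lem:geometry}, if $O$ is anchored at $x$ and $|O|_1\le C$, then $\tilde O$ may be truncated to $B(x,r)$ with $r=L/50$, up to $\approx$. Let $q_x$ be this truncation for $N_{\{x\}}$. We truncate the terms of $\tilde H$ and $\tilde J_j^\pm$ in the same way whenever we discuss supports.

Since $U$ is neutral,
\[
\tilde N_{X_j}-N_{X_j}\approx\sum_{x\in X_j}(q_x-N_{\{x\}})\approx-\sum_{x\notin X_j}(q_x-N_{\{x\}}).
\]
The last sum lies in $\A(B(\Lambda\setminus X_j,r))$. We apply the conditional expectation onto this algebra to the middle sum. Let $Y_j$ be the union of the clusters that meet $X_j$. Absorbing the on-site terms of $N_{X_j}-N_{Y_j}$, we obtain
\begin{equation}\label{eq:dressed}
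\tilde N_{X_j}\approx N_{Y_j}+T_j^-+T_j^+ .
\end{equation}
Here $T_j^\pm$ is a sum of neutral self-adjoint terms of diameter at most $2r$, lying within distance $r+1$ of $\partial_j^\pm$. The vector $\Phi$ is an eigenvector of $N_{Y_j}$.

Put $Z^\pm=\tilde J_j^\pm-i[T_j^\pm,\tilde H]$. By \eqref{eq:dressed},
\[
(Z^-+Z^+)\Phi\approx i[N_{Y_j},\tilde H]\Phi=0 .
\]
The operators $Z^\pm$ are supported, up to $\approx$, within $L/10$ of the two lines. No cluster meets both strips, so their covariance in $\Phi$ is $\approx0$. The variance of $Z^-$ is then $\approx0$ as well, and therefore
\[
\tilde R\tilde J_j^-\Phi\approx\tilde R\,i[T_j^-,\tilde H]\Phi=-i\big(T_j^--\langle T_j^-\rangle\big)\Phi .
\]
This gives $\sigma(\bar H)\approx-i\langle[T_1^-,T_2^-]\rangle$.

Finally, $\tilde N_{X_1}$ and $\tilde N_{X_2}$ commute, as do $N_{Y_1}$ and $N_{Y_2}$. With $T_j=T_j^-+T_j^+$, Equation \eqref{eq:dressed} gives
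\[
[N_{Y_1},T_2]+[T_1,N_{Y_2}]+[T_1,T_2]\approx0 .
\]
A neutral term commutes with $N_{Y_j}$ unless its support meets both $Y_j$ and its complement. The left side is thus a sum of four traceless operators, supported within $L/10$ of the four points where the lines cross. Taking the conditional expectation onto the neighbourhood of $\partial_1^-\cap\partial_2^-$ yields
\[
[N_{Y_1},T_2']+[T_1',N_{Y_2}]+[T_1^-,T_2^-]\approx0 ,
\]
where $T_j'$ collects the terms of $T_j^-$ near that point. The first two commutators have expectation zero in the eigenvector $\Phi$. Hence $\langle[T_1^-,T_2^-]\rangle\approx0$.
\end{proof}

\subsection{The density}
It remains to show that the density really varies on $I$. Suppose that $\bP(\xi_x=1)=\rho$ and $W_x=\dG(u_x)$, where $u_x$ is a fixed Hermitian matrix $u$ placed at the site $x$. Suppose also that $h+u_0$ has an eigenvalue $\mu_*$ with $[\mu_*-t,\mu_*+t]\subset I$ for some $t>0$. Let $n_L(\mu)=L^{-d}\,\bE\langle N\rangle$ be the mean density in the ground state of $H=H(\mu)$.

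\begin{prop}\label{prop:compressible}
If $\eps$ and $\rho$ are small and $0<\eta\le\eps$, then for large $L$ the function $n_L$ is continuous and
\[
n_L(\mu_*+t)-n_L(\mu_*-t)\ge\rho/4 .
\]
\end{prop}

\begin{proof}
The ground energy $E(\mu)$ is piecewise affine, with slope $-\langle N\rangle$. The on-site energies have a joint density, so a given $\mu$ is almost surely not a corner. Continuity of $n_L$ follows by dominated convergence.

Truncating the bound state gives a unit vector $\varphi$, supported in a ball $B(0,r)$, with $\|(h+u_0-\mu_*)\varphi\|\le t/24$. Call an impurity \emph{isolated} if there is no other within distance $2r$, and let $j$ be the number of these. Then $\bE j\ge\rho L^d/2$ for small $\rho$. For an isolated impurity let $c$ annihilate the translate of $\varphi$. For small $\eps$,
\[
\|[H(\mu_*),c]\|\le t/24+Cr^d\eps\le t/12 .
\]

The channels $O\mapsto cOc^*+c^*cOc^*c$ and $O\mapsto c^*Oc+cc^*Occ^*$ fill and empty this mode. Each changes $H(\mu_*)$ by at most $t/4$ in norm. The $j$ modes are orthogonal. Filling all of them in a ground state of $H(\mu_*)$, or emptying all of them, gives two states with excess energy at most $jt/4$ whose mean particle numbers differ by $j$. Using these as trial states at $\mu_*\pm t$ gives
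\[
2E(\mu_*)-E(\mu_*+t)-E(\mu_*-t)\ge jt/2 .
\]
By concavity the left side is at most $t$ times the difference of the particle numbers at $\mu_*\pm t$. Now take expectations.
\end{proof}

\begin{cor}[Hall plateau]\label{cor:plateau}
Let $d=2$ and assume the hypotheses of Theorem \ref{thm:main} and Proposition \ref{prop:compressible}. For large $L$ the mean density takes all values in an interval of length at least $\rho/4$ as $\mu$ runs through $I$. At each of these values, $|2\pi\sigma(H)-\Ch(P)|\le e^{-\sqrt L}$ with probability at least $1-e^{-c(\log L)^{5/4}}$.
\end{cor}

The particle number can change only where the gap closes. So the corollary lies outside the scope of theorems that assume a gap throughout $I$.

\subsection{The Haldane--Hubbard model}
As an example, let $h$ be the Haldane Hamiltonian \cite{Hal} with spin, so that $\Ch(P)=\pm2$ in the topological phase. Let $V_x$ be a small Hubbard interaction of either sign, and let $I$ be a compact interval with non-empty interior in the gap.

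The on-site Green matrix $\langle0|(h-\mu)^{-1}|0\rangle$ is strictly increasing in $\mu$. It therefore has an eigenvalue $s\ne0$ at some interior point $\mu_*$ of $I$, and the scalar potential $u=-1/s$ binds a state at $\mu_*$. With dilute impurities of this kind and the term $\eta\,\Xi$, the Hall conductance stays at $\pm2e^2/h$ while the impurity band is filled. The same argument applies to any gap of the Hofstadter model with rational flux.

\section{Open problems}

{\bf Disorder of finite range.}
We have not proved our results for on-site disorder alone. By Remark \ref{rem:wegner}, what is missing is an estimate on the lowest gap of a finite disordered region. The obstacle is that two low-lying states of a large cluster might agree on all observables of bounded range.

{\bf Torsion invariants.}
With odd time-reversal symmetry, an island holding an odd number of electrons is Kramers degenerate and so is always resonant. The exact decimation of Section \ref{sec:decimation} would leave a random system of local moments. It is natural to ask whether the $\Z_2$-invariants considered in \cite{BKR} survive in its ground state.

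{\bf The edge.}
Theorem \ref{thm:main}(4) shows that a boundary does not affect the bulk state. If the boundary sites are treated as impurities, the decimation produces an exact effective Hamiltonian for the ground state near the edge. We have not analysed the currents that it carries.

{\bf Dynamics.}
Our conductance is the adiabatic response of a finite sample. Taking the volume to infinity before the frequency to zero would require control of excited states, which the decimation does not provide.

\end{document}
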